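\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\im}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\poly}{poly}
\newcommand{\numP}{\#\mathsf{P}}
\newcommand{\Far}{\ensuremath{\mathsf{FarMatchings}}}
\newcommand{\Est}{\mathsf{Est}}
\newcommand{\ZI}{Z^{\mathrm{Is}}}
\def\Bezakova{Bez\'{a}kov\'{a}}

\title{Approximating the matching polynomial close to its zeros}
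\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The zeros of the matching polynomial lie on the negative real axis. \Bezakova, Galanis, Goldberg and \v{S}tefankovi\v{c} proved that approximating the polynomial is \#P-hard on the part of the axis where zeros accumulate, and the known algorithms take time exponential in $1/\delta$ at distance $\delta$ from it.

We show that the hardness is confined to tiny neighbourhoods of the zeros of the input graph. For any $n$-vertex graph and any complex $\gamma$ with $|\gamma|\leq 1/\delta$ at distance at least $\delta$ from the zeros of that graph, the matching polynomial at $\gamma$ can be approximated within relative error $\eps$ by a randomised algorithm in time $\exp(O(\log^2(n/\eps\delta)))$, and by a quantum algorithm in time $\poly(n/\eps\delta)$. So for every graph, the value and the sign can be found in quasi-polynomial time, and in quantum polynomial time, at most points of any fixed interval of the \#P-hard half-line. All the zeros can be located to inverse-polynomial precision in the same time.

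The same results hold for the ferromagnetic Ising model, on and near the Lee--Yang circle. The randomised algorithm also approximates the independence polynomial at inverse-polynomial distance from Shearer's boundary. It works by numerical path following on the exponentially large tree of self-avoiding walks, with each Newton step carried out by a branching process.
\end{abstract}

\section{Introduction}

This paper is about the cost of approximating the matching polynomial near its zeros. For a graph $G$ with set of matchings $\mathcal{M}_G$ and a complex edge activity $\gamma$, this polynomial is
\[Z_G(\gamma)=\sum_{M\in\mathcal{M}_G}\gamma^{|M|}.\]
Heilmann and Lieb~\cite{HL} proved that its zeros are negative reals, which are at most $-1/(4(\Delta-1))$ if $G$ has maximum degree $\Delta\geq 2$. Previous work on approximating $Z_G(\gamma)$ falls into three cases.

\begin{itemize}
\item {\bf Positive activities:\quad}
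There is an FPRAS for all graphs, due to Jerrum and Sinclair~\cite{JS89}, and an FPTAS for graphs of bounded degree, due to Bayati et al.~\cite{Bayati}. Yin and Zhang~\cite{YZ} recently gave a deterministic quasi-polynomial time algorithm for all graphs, by extrapolating from small activities.

\item {\bf Complex activities off the negative real axis:\quad}
For fixed $\gamma$, Patel and Regts~\cite{PR} obtained an FPTAS for graphs of bounded degree from Barvinok's interpolation method~\cite{Barvinok}. \Bezakova, Galanis, Goldberg and \v{S}tefankovi\v{c}~\cite{BGGS} used correlation decay to handle graphs with connective constant at most $\Delta$. The exponent in their running time contains the term $\sqrt{\hat\gamma\Delta}\log\Delta$, where $\hat\gamma=2|\gamma|/(1+\cos(\arg\gamma))$. If $\gamma$ lies at height $\delta$ above a fixed negative number, this term has order $1/\delta$. Interpolation has the same weakness near the zeros. At $\delta=1/n$, neither method improves on exponential time.

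\item {\bf Negative activities:\quad}
For $\Delta\geq3$ and rational $\gamma<-1/(4(\Delta-1))$, it is $\numP$-hard to approximate $|Z_G(\gamma)|$, or to find the sign of $Z_G(\gamma)$, on graphs of maximum degree $\Delta$~\cite{BGGS}.
\end{itemize}

Together with similar theorems for other models~\cite{BGPR,deBoer}, these results support the principle that approximation is intractable where the zeros of a \emph{class} of graphs accumulate. They do not say whether hardness has already set in when $\gamma$ is polynomially close to the axis, or whether a given graph can be hard at a typical negative $\gamma$. We show that what matters is the distance from $\gamma$ to the at most $n/2$ zeros of the \emph{input graph}. Consider the following problem.

\begin{description}
\item[\it Name] \Far.
\item[\it Instance] A graph $G$ with $n$ vertices, rationals $\eps,\delta\in(0,1)$, and $\gamma\in\mathbb{Q}[\im]$ such that $|\gamma|\leq1/\delta$ and every zero of $Z_G$ is at distance at least $\delta$ from $\gamma$.
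\item[\it Output] A number of the form $Z_G(\gamma)\e^{z}$, where $z\in\mathbb{C}$ and $|z|\leq\eps$.
\end{description}

There is no restriction on the degrees of $G$, and $\gamma$ may be a negative real. In that case the output determines the sign of $Z_G(\gamma)$. Our main result is the following.

\begin{theorem}\label{thm:classical}
There is a randomised algorithm that solves \Far\ in time $\exp(O(\log^2(n/\eps\delta)))$.
\end{theorem}

On a quantum computer, polynomial time suffices. The error is still relative, even when $Z_G(\gamma)$ is exponentially smaller than the terms that make it up.

\begin{theorem}\label{thm:quantum}
There is a quantum algorithm that solves \Far\ in time $\poly(n/\eps\delta)$.
\end{theorem}

Since $Z_G$ has at most $n/2$ zeros, no graph is hard at more than a small fraction of the activities covered by the hardness theorem of~\cite{BGGS}.

\begin{corollary}\label{cor:most}
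For every $n$-vertex graph $G$ and all rational $\eps,\delta\in(0,1)$, these algorithms approximate $Z_G(\gamma)$ and find its sign at every rational $\gamma\in[-1/\delta,0]$ outside a union of at most $n/2$ intervals of length $2\delta$.
\end{corollary}

The exceptional intervals can be found as well. It is customary to describe the zeros through the polynomial $\mu_G(\theta)=\sum_{M\in\mathcal{M}_G}(-1)^{|M|}\theta^{n-2|M|}$. Its zeros $\theta_1\leq\dots\leq\theta_n$ are real, and the zeros of $Z_G$ are the numbers $-1/\theta_j^2$ with $\theta_j>0$.

\begin{theorem}\label{thm:zeros}
Given $G$ and $\eps\in(0,1)$, all of $\theta_1,\dots,\theta_n$ can be computed within additive error $\eps$ in randomised time $\exp(O(\log^2(n/\eps)))$, and in quantum time $\poly(n/\eps)$.
\end{theorem}

For comparison, the general method of Anari et al.~\cite{AOSS} finds the largest zero within a factor $1+\eps$ from about $\eps^{-1/2}\log n$ coefficients, at a cost exponential in that number.

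The distance $\delta$ cannot be allowed to become exponentially small, even off the axis.

\begin{theorem}\label{thm:hard}
Fix $\Delta\geq3$ and rationals $\gamma<-1/(4(\Delta-1))$ and $c>0$. It is $\numP$-hard to approximate $|Z_G(\gamma+2^{-\lceil n^c\rceil}\im)|$ within a factor $1.001$ on $n$-vertex graphs of maximum degree $\Delta$.
\end{theorem}

Our algorithms for matchings come from a multivariate statement. Give each edge a weight $w_e\in[0,1]$ and each vertex a complex activity $x_v$. Writing $\mathsf{ver}(M)$ for the set of vertices covered by $M$, let
\[P_G(\x)=\sum_{M\in\mathcal{M}_G}\ \prod_{e\in M}w_e\prod_{v\notin\mathsf{ver}(M)}x_v.\]
This polynomial does not vanish when every $x_v$ has positive real part~\cite{HL}. Let $\Lambda_G(\x)$ be the branch of its logarithm on that domain which is real at positive real $\x$.

\begin{theorem}\label{thm:half}
Let $G$ be an $n$-vertex graph with edge weights in $[0,1]$ and degrees at most $\Delta$, where $2\leq\Delta\leq n$. Let $\eps,\delta\in(0,1)$ and $K\geq1$, and suppose that $\Re x_v\geq\delta$ and $|x_v|\leq K$ for all $v$. Then $\Lambda_G(\x)$ can be computed within additive error $\eps$ in randomised time $(nK/\eps\delta)^{O(\log(\Delta/\delta))}$, and in quantum time $\poly(nK/\eps\delta)$.
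\end{theorem}

The polynomial $Z_G(\gamma)$ corresponds to $x_v=\gamma^{-1/2}$, which has real part $\hat\gamma^{-1/2}$. So on graphs of maximum degree $\Delta$, and for $\hat\gamma>1$, randomisation reduces the exponent $\sqrt{\hat\gamma\Delta}\log\Delta$ of~\cite{BGGS} to $O(\log(\hat\gamma\Delta))$.

We next turn to two other models. The ferromagnetic Ising model on $G=(V,E)$, with interactions $b_e\in[0,1]$, has partition function
\[\ZI_G(\lambda)=\sum_{U\subseteq V}\lambda^{|U|}\prod_{e\in E:\,|e\cap U|=1}b_e.\]
Its zeros lie on the unit circle~\cite{LY}. They are closed under conjugation, and we write them as $\e^{\im\phi_j}$ with $|\phi_1|\leq\dots\leq|\phi_n|\leq\pi$. There is an FPRAS for positive $\lambda$~\cite{JS93}, and an FPTAS for bounded degree and fixed $|\lambda|\neq1$~\cite{LSS}. Buys, Galanis, Patel and Regts~\cite{BGPR} proved $\numP$-hardness on the arcs where the zeros accumulate.

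\begin{theorem}\label{thm:ising}
Given an $n$-vertex ferromagnetic Ising model, $\eps,\delta\in(0,1)$, and $\lambda\in\mathbb{Q}[\im]$ at distance at least $\delta$ from every zero of $\ZI_G$, a number $\ZI_G(\lambda)\e^z$ with $|z|\leq\eps$ can be computed in randomised time $\exp(O(\log^2(n/\eps\delta)))$, and in quantum time $\poly(n/\eps\delta)$. The angles $|\phi_1|,\dots,|\phi_n|$ can be computed within additive error $\eps$ in the time bounds of Theorem~\ref{thm:zeros}.
\end{theorem}

Finally, let $I_G(\mathbf{z})=\sum_{U}\prod_{v\in U}z_v$, where $U$ ranges over the independent sets of $G$. We say that $\mathbf{z}$ satisfies \emph{Shearer's condition with slack $\delta$} if $I_G(\mathbf{y})\neq0$ whenever $|y_v|\leq(1+\delta)|z_v|$ for all $v$; see~\cite{SS}. Under this condition, Harvey, Srivastava and Vondr\'ak~\cite{HSV} approximate $I_G(\mathbf{z})$ deterministically in time $(n/\eps\delta)^{O(\log\Delta/\sqrt\delta)}$.

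\begin{theorem}\label{thm:shearer}
Given an $n$-vertex graph $G$, $\eps,\delta\in(0,1)$, and $\mathbf{z}$ satisfying Shearer's condition with slack $\delta$, a number $I_G(\mathbf{z})\e^{z'}$ with $|z'|\leq\eps$ can be computed in randomised time $(n/\eps\delta)^{O(\log(n/\delta))}$.
\end{theorem}

The randomised algorithms evaluate the usual recurrence on the tree of self-avoiding walks~\cite{Godsil,Weitz}. Near the zeros, correlations can persist to depth polynomial in $1/\delta$, so truncating the tree is too expensive. Instead, we approach the target activity in logarithmically many steps, each of which shrinks the distance to the boundary by a constant factor. At each step we \emph{predict} the value at a node by polynomial extrapolation from earlier steps. This loses a quarter of the correct digits, and repeating it would bring back the exponential cost. We therefore \emph{correct} the prediction by one step of Newton's method, applied to the equations at all nodes of the tree at once, which restores the lost digits. The Newton step is a sum over exponentially many nodes. But the total influence of the descendants of a node is only polynomial, so a branching process of polynomial size estimates the sum.

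Several ingredients are classical. Predictor--corrector methods are standard in numerical analysis~\cite{AG}. Solving linear systems by random walks goes back to von Neumann and Ulam (see~\cite{FL}), and Halton~\cite{Halton} applied this to the residual of an approximate solution. Nested sampling for nonlinear equations appears in multilevel Picard methods~\cite{EHJK}. Extrapolation through a zero-free region is the idea behind~\cite{Barvinok,YZ}. The quantum algorithm applies matrix inversion~\cite{HHL,GSLW} to Godsil's tree, in the spirit of the NAND-tree algorithm of Farhi, Goldstone and Gutmann~\cite{FGG}. To our knowledge, these tools have not previously been used to approach the zeros of a partition function. We leave open whether Theorem~\ref{thm:classical} can be made polynomial, or deterministic.

\section{Preliminaries}\label{sec:prelims}

Graphs are simple, and input graphs have $n\geq2$ vertices. Numerical inputs lie in $\mathbb{Q}[\im]$. All running times omit a factor that is polynomial in the bit length of the input. Randomised and quantum algorithms succeed with probability at least $3/4$. When we call an algorithm many times, we first reduce its failure probability by repeating it and taking the medians of the real and imaginary parts. We write $\Log$ for the principal logarithm.

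We include the short proof of the following form of the Heilmann--Lieb theorem.

\begin{lemma}[\cite{HL}]\label{lem:HL}
Suppose that $\Re x_v>0$ for all $v$. Then $P_G(\x)\neq0$, and the ratio $g(G,v)=P_{G-v}(\x)/P_G(\x)$ satisfies
\begin{equation}\label{eq:rec}
g(G,v)=\frac{1}{x_v+\sum_{v'\sim v}w_{vv'}\,g(G-v,v')},\qquad \Re g(G,v)>0,\qquad |g(G,v)|\leq\frac1{\Re x_v}.
\end{equation}
\end{lemma}
\begin{proof}
Use induction on the number of vertices, starting from $P_\emptyset=1$. Dividing the identity $P_G=x_vP_{G-v}+\sum_{v'\sim v}w_{vv'}P_{G-v-v'}$ by $P_{G-v}$ shows that $P_G/P_{G-v}$ is the denominator in~\eqref{eq:rec}. Its real part is at least $\Re x_v$, and all the claims follow.
\end{proof}

List the vertices as $v_1,\dots,v_n$ and let $G_j=G-\{v_1,\dots,v_{j-1}\}$. Then
\begin{equation}\label{eq:telescope}
\Lambda_G(\x)=-\sum_{j=1}^n\Log g(G_j,v_j),
\end{equation}
since the right-hand side is a holomorphic logarithm of $P_G$ that is real at positive $\x$. When all edge weights are $1$ and all $x_v$ equal $Q$, we write $P_G(Q)$ and $\Lambda_G(Q)$. In this case
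\begin{equation}\label{eq:uni}
P_G(Q)=Q^nZ_G(Q^{-2})=\prod_{j=1}^n(Q-\im\theta_j).
\end{equation}

The next lemma lets us move an evaluation point slightly.

\begin{lemma}\label{lem:move}
Let $p$ be a polynomial of degree at most $d$ whose zeros are at distance at least $\delta$ from $a$. If $|a'-a|\leq\delta/2$, then $p(a')=p(a)\e^z$ with $|z|\leq2d|a'-a|/\delta$.
\end{lemma}
\begin{proof}
The ratio $p(a')/p(a)$ is the product of $1+(a'-a)/(a-a_j)$ over the zeros $a_j$, and $|\Log(1+t)|\leq2|t|$ for $|t|\leq1/2$.
\end{proof}

We will also use two known theorems. The second follows from the block-encoding of sparse matrices and the inversion procedure in~\cite{GSLW}, followed by a Hadamard test.

\begin{theorem}[Lee and Yang~\cite{LY}]\label{thm:LY}
If all $b_e\in[0,1]$ and all $|\lambda_v|<1$, then
\[\sum_{U\subseteq V}\ \prod_{v\in U}\lambda_v\prod_{e:\,|e\cap U|=1}b_e\neq0.\]
\end{theorem}

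\begin{theorem}[\cite{HHL,GSLW}]\label{thm:HHL}
Let $H$ be a $2^q\times2^q$ complex matrix with at most $d$ non-zero entries in each row and column, and with $\|H\|,\|H^{-1}\|\leq\kappa$. Suppose that the positions of the non-zero entries in a given row or column, and their values to a given number of bits, can be computed in classical polynomial time. Then a quantum algorithm estimates any given entry of $H^{-1}$ within additive error $\eps$ in time $\poly(qd\kappa/\eps)$.
\end{theorem}

\section{Algorithms for vertex activities in the right half-plane}

This section proves Theorem~\ref{thm:half}. We first state a general lemma about recurrences on large trees, whose proof is deferred to Section~\ref{sec:key}.

\subsection{Tame tree recurrences}

A \emph{tree recurrence} consists of a finite tree $T$ with root $r$ and, for each node $u$, a rational function $F_u(s,\mathbf{y})$. Here $s$ is a complex parameter and $\mathbf{y}$ has a coordinate $y_c$ for each child $c$ of $u$. The \emph{values} of the recurrence are defined from the leaves upwards by
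\[g_u(s)=F_u\big(s,(g_c(s))_c\big).\]
For a child $c$ of $u$, let $a_c(s)$ be the derivative $\partial F_u/\partial y_c$ at this point. Let $T_u$ be the subtree rooted at $u$. The \emph{influence} $A_s(u,u')$ of $u'\in T_u$ is the product of $|a_c(s)|$ over the nodes $c\neq u$ on the path from $u$ to $u'$. In particular, $A_s(u,u)=1$.

The tree will be exponentially large. We call the recurrence \emph{explicit} if its nodes have names of polynomial length and if, from the name of $u$, we can in polynomial time list the children of $u$ and evaluate $F_u$ and the derivatives $\partial F_u/\partial y_c$ exactly, at points with coordinates in $\mathbb{Q}[\im]$ where they are defined.

\begin{definition}\label{def:tame}
Let $N\geq32$ be an integer and $0<\delta\leq S$ be rationals. An explicit tree recurrence is \emph{$(N,\delta,S)$-tame} if $T$ has depth at most $N$, each node has at most $N$ children, and the following hold for every node $u$.
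\begin{description}
\item[(T1)] The function $g_u$ is holomorphic for $\Re s>0$, and $|g_u(s)|\leq N$ for $\Re s\geq\delta/2$.
\item[(T2)] For $s\in[\delta,S]$, the function $F_u(s,\cdot)$ is holomorphic and bounded in modulus by $N$ on the polydisc $\{\mathbf{y}:|y_c-g_c(s)|\leq1/N\text{ for all }c\}$.
\item[(T3)] For $s\in[\delta,S]$, we have $\sum_{u'\in T_u}A_s(u,u')\leq N$.
\item[(T4)] Given $u$ and rationals $s\geq S$ and $\xi\in(0,1)$, a deterministic algorithm computes $g_u(s)$ within additive error $\xi$ in time $\poly(N/\xi)$.
\end{description}
\end{definition}

\begin{lemma}\label{lem:key}
There is a randomised algorithm that, given an $(N,\delta,S)$-tame recurrence and $\eps\in(0,1)$, computes $g_r(\delta)$ within additive error $\eps$ with probability at least $1-2^{-N}$, in time $(N/\eps)^{O(1+\log(S/\delta))}$.
\end{lemma}

\subsection{The recurrence for matchings}

Let $G,\x,\Delta,\delta,K$ be as in Theorem~\ref{thm:half}, let $G'$ be an induced subgraph of $G$, and let $v$ be a vertex of $G'$. Let $T$ be the self-avoiding walk tree~\cite{Godsil}. Its nodes are the paths of $G'$ that start at $v$, and the children of a path are its extensions by one edge. For a node $u$, write $x_u$ for the activity of the last vertex of the path, and $w_u$ for the weight of its last edge. Set
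\begin{equation}\label{eq:F}
F_u(s,\mathbf{y})=\frac{1}{x_u-\delta+s+\sum_cw_cy_c}.
\end{equation}
For $\Re s>0$, Lemma~\ref{lem:HL} applies to the activities $x_v-\delta+s$. It shows that $g_u(s)$ is the ratio at the last vertex of $u$, in the graph obtained from $G'$ by deleting the earlier vertices of $u$. Therefore
\begin{equation}\label{eq:gbounds}
g_r(\delta)=g(G',v),\qquad \Re g_u(s)>0,\qquad |g_u(s)|\leq1/\Re s.
\end{equation}
Let $L=4K\Delta/\delta$. For $s\in[\delta,2\Delta]$, the denominator in~\eqref{eq:F} at the true values has modulus at most $K+2\Delta+\Delta/\delta\leq L$, so
\begin{equation}\label{eq:lower}
|g_u(s)|\geq1/L.
\end{equation}

\begin{lemma}\label{lem:matchtame}
The recurrence~\eqref{eq:F} is $(N,\delta,2\Delta)$-tame for $N=\lceil32n^2K^2/\delta^4\rceil$.
\end{lemma}
\begin{proof}
The recurrence is explicit, and its depth and degrees are at most $n$. Condition (T1) follows from~\eqref{eq:gbounds}. On the polydisc in (T2), the denominator in~\eqref{eq:F} has real part at least $\delta-\Delta/N\geq\delta/2$, so (T2) holds.

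For (T3), fix $s\in[\delta,2\Delta]$. We have $a_c=-w_cg_u^2$ for each child $c$ of $u$. Taking real parts in the recurrence gives
\[\Re g_u=|g_u|^2\Big(\Re x_u-\delta+s+\sum_cw_c\Re g_c\Big)\geq\delta|g_u|^2+\sum_c|a_c|\Re g_c.\]
Iterating this inequality down the tree, we obtain
\[\delta\sum_{u'\in T_u}A_s(u,u')\,|g_{u'}|^2\leq\Re g_u\leq1/\delta.\]
By~\eqref{eq:lower}, the total influence is at most $L^2/\delta^2\leq N$.

For (T4), let $s\geq2\Delta$. Assign the value $0$ to the nodes $k$ levels below $u$, and compute values $g'$ above them from the recurrence. Both $g$ and $g'$ have non-negative real part and modulus at most $1/(2\Delta)$. At each node $u'$ above the cut,
\[|g_{u'}-g'_{u'}|\leq|g_{u'}||g'_{u'}|\sum_c|g_c-g'_c|\leq\frac1{4\Delta}\max_c|g_c-g'_c|.\]
So the error at $u$ is at most $(4\Delta)^{-k}$. The least $k$ for which this is at most $\xi$ requires visiting at most $2\Delta^k\leq2\Delta/\xi$ nodes.
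\end{proof}

\subsection{The quantum algorithm}

\begin{lemma}\label{lem:qratio}
The ratio $g(G',v)$ can be computed within additive error $\eps$ in quantum time $\poly(nK/\eps\delta)$.
\end{lemma}
\begin{proof}
Define a matrix $H$ indexed by the nodes of $T$ by $H_{uu}=x_u$ and $H_{uc}=H_{cu}=\im\sqrt{w_c}$ for each child $c$ of $u$. All other entries are zero. Encode the nodes by strings of $O(n\log n)$ bits, and extend $H$ by the identity on the strings that encode no node. Each row and column has at most $\Delta+1$ non-zero entries, which are easy to compute, and $\|H\|\leq K+\Delta$. The off-diagonal part of $H$ is skew-Hermitian. Hence $\Re(\psi^*H\psi)\geq\delta\|\psi\|^2$ for all vectors $\psi$, and so $\|H^{-1}\|\leq1/\delta$.

Write $g_u=g_u(\delta)$. Define $\psi_r=g_r$ and $\psi_c=-\im\sqrt{w_c}\,g_c\psi_u$ for each child $c$ of $u$, and let $\psi$ vanish elsewhere. The recurrence gives $x_u\psi_u+\sum_c\im\sqrt{w_c}\,\psi_c=\psi_u/g_u$. So $(H\psi)_r=1$, while $(H\psi)_c=\im\sqrt{w_c}\,\psi_u+\psi_c/g_c=0$ for a node $c$ with parent $u$. Thus $(H^{-1})_{rr}=g_r$, and Theorem~\ref{thm:HHL} applies.
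\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:half}}

\begin{proof}[Proof of Theorem~\ref{thm:half}, assuming Lemma~\ref{lem:key}]
For each ratio $g=g(G_j,v_j)$ in~\eqref{eq:telescope}, compute $\hat g$ with $|\hat g-g|\leq\eps/(4nL)$. Use Lemmas~\ref{lem:key} and~\ref{lem:matchtame} in the randomised case, and Lemma~\ref{lem:qratio} in the quantum case. This takes the stated time. Since $\Re g>0$, the disc of radius $|g|/2$ about $g$ avoids $(-\infty,0]$. By~\eqref{eq:lower} it contains $\hat g$, and
\[|\Log\hat g-\Log g|\leq2|\hat g-g|/|g|\leq\eps/(2n).\]
We output $-\sum\Log\hat g$, evaluated within $\eps/2$.
\end{proof}

\section{Proof of Theorems~\ref{thm:classical}, \ref{thm:quantum} and~\ref{thm:zeros} (the negative real axis)}\label{sec:axis}

\begin{proof}[Proof of Theorems~\ref{thm:classical} and~\ref{thm:quantum}]
Let $\eta=\eps\delta/(4n)$. Let $\gamma_0=\gamma+\im\eta$ if $\Im\gamma\geq0$, and $\gamma_0=\gamma-\im\eta$ otherwise. By approximating a square root, find $Q\in\mathbb{Q}[\im]$ with $\Re Q>0$ such that $\gamma'=Q^{-2}$ is within $\eta/2$ of $\gamma_0$. Then
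\[|\gamma'-\gamma|\leq2\eta,\qquad|\Im\gamma'|\geq\eta/2,\qquad|\gamma'|\leq2/\delta.\]
Since $Z_G$ has degree at most $n/2$, Lemma~\ref{lem:move} gives $Z_G(\gamma')=Z_G(\gamma)\e^z$ with $|z|\leq\eps/2$.

We have $|Q|\leq2/\eta$. Also $|\Im\gamma'|/|\gamma'|^2=|\Im(Q^2)|\leq2|Q|\Re Q$, so
\[\Re Q\geq\frac{|\Im\gamma'|}{2|\gamma'|^{3/2}}\geq\frac{\eta\delta^2}{12}.\]
Thus $|Q|$ and $1/\Re Q$ are at most $\poly(n/\eps\delta)$. Theorem~\ref{thm:half} with $\Delta=n$ computes $\Lambda_G(Q)$ within $\eps/4$ in the required time. By~\eqref{eq:uni}, $Z_G(\gamma')=Q^{-n}\exp\Lambda_G(Q)$, and we output a sufficiently accurate evaluation of this expression at our estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
The $\theta_j$ are symmetric about $0$, and $|\theta_j|\leq n$ because $\sum_j\theta_j^2=2|E(G)|$. By~\eqref{eq:uni}, we have $\Lambda_G(Q)=\sum_j\Log(Q-\im\theta_j)$ for $\Re Q>0$, since both sides are holomorphic logarithms of $P_G$ that are real for $Q>0$. Let $h=\eps/2$ and $\eta=h/(2n)$. For real $t$, define
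\[\Phi(t)=\frac n2+\frac1\pi\Im\Lambda_G(\eta+\im t)=\sum_{j=1}^n\Big(\frac12+\frac1\pi\arctan\frac{t-\theta_j}{\eta}\Big).\]
Each summand lies in $(0,1)$. It is at least $1-\frac1{2\pi n}$ if $\theta_j\leq t-h$, and at most $\frac1{2\pi n}$ if $\theta_j\geq t+h$.

Use Theorem~\ref{thm:half} to compute $\Lambda_G(\eta+\im t)$ within $1/2$ at every multiple $t$ of $h$ in $[-n-1,n+1]$. The resulting estimates $\hat\Phi(t)$ satisfy
\begin{equation}\label{eq:count}
\#\{j:\theta_j\leq t-h\}-\tfrac12<\hat\Phi(t)<\#\{j:\theta_j<t+h\}+\tfrac12.
\end{equation}
Let $\hat\theta_j$ be the least of these points at which $\hat\Phi\geq j-\frac12$. By~\eqref{eq:count}, this inequality holds whenever $t\geq\theta_j+h$ and fails whenever $t\leq\theta_j-h$. Hence $|\hat\theta_j-\theta_j|\leq2h=\eps$.
\end{proof}

\section{Proof of Lemma~\ref{lem:key} --- predicting and correcting}\label{sec:key}

Fix an $(N,\delta,S)$-tame recurrence and $\eps\in(0,1)$. Throughout this section,
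\begin{equation}\label{eq:params}
m=\lceil\log_2(N/\eps)\rceil,\qquad\xi=2^{-12m},\qquad\zeta=2\cdot2^{-9m},\qquad\alpha=2^{-15}.
\end{equation}
Note that $2^m\geq N\geq32$ and $\zeta\leq2N^{-9}$. The predictor turns values of accuracy $\xi$ at parameters above $(1+\alpha)s$ into values of accuracy $\zeta$ at $s$. The corrector improves the accuracy from $\zeta$ back to $\xi$.

\subsection{The predictor}

For $s\geq\delta$ and $j\in\{m+1,\dots,2m\}$, let
\[s_j=\Big(1+\frac{\alpha j}{m}\Big)s,\qquad\ell_j=\prod_{\substack{m<k\leq2m\\k\neq j}}\frac{k}{k-j}.\]

\begin{lemma}\label{lem:predict}
Let $s\geq\delta$ and let $u$ be a node. If $|f_j-g_u(s_j)|\leq\xi$ for all $j$, then $\big|\sum_j\ell_jf_j-g_u(s)\big|\leq\zeta$.
\end{lemma}
\begin{proof}
The sum $\sum_j\ell_jg_u(s_j)$ is the value at $s$ of the polynomial of degree less than $m$ that interpolates $g_u$ at the points $s_j$. By the residue theorem,
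\[g_u(s)-\sum_j\ell_jg_u(s_j)=\frac1{2\pi\im}\oint_{|t-s|=s/2}\frac{g_u(t)}{t-s}\prod_j\frac{s-s_j}{t-s_j}\,dt.\]
On the contour we have $|g_u(t)|\leq N$ by (T1). Moreover $|s-s_j|\leq2\alpha s$ and $|t-s_j|\geq s/4$. So the right-hand side has modulus at most $N(8\alpha)^m=N\xi$. Next,
\[|\ell_j|=\frac{(2m)!}{m!\,j\,(j-m-1)!\,(2m-j)!}=\frac mj\binom{2m}{m}\binom{m-1}{j-m-1},\]
and hence $\sum_j|\ell_j|\leq8^m$. The total error is at most $(N+8^m)\xi\leq2\cdot8^m\xi=\zeta$.
\end{proof}

\subsection{The corrector}

Fix $s\in[\delta,S]$ and omit it from the notation. Suppose that each node $u$ has been given a number $\hat g_u$, and that
\begin{equation}\label{eq:good}
|\hat g_u-g_u|\leq\zeta\quad\text{for every node $u$ of $T$.}
\end{equation}
For a node $u$, write $\hat{\mathbf{y}}=(\hat g_c)_c$ for the numbers at its children, and define
\[\rho_u=F_u(\hat{\mathbf{y}})-\hat g_u,\qquad\hat a_c=\frac{\partial F_u}{\partial y_c}(\hat{\mathbf{y}}).\]
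The \emph{Newton correction} is defined from the leaves upwards by
\begin{equation}\label{eq:newton}
h_u=\rho_u+\sum_c\hat a_ch_c.
\end{equation}
Let $b_c$ be the least positive integer multiple of $\zeta$ that is at least $|\hat a_c|$. Let $B$ be the matrix indexed by the nodes whose $(u,c)$ entry is $b_c$ when $c$ is a child of $u$, and whose other entries are zero. It is nilpotent, so $(I-B)^{-1}=\sum_kB^k$ exists and has non-negative entries. We write $\|\cdot\|_\infty$ for the maximum absolute row sum of a matrix.

\begin{lemma}\label{lem:correct}
Assume~\eqref{eq:good}. Then $\|(I-B)^{-1}\|_\infty\leq2N$, and every node $u$ satisfies $|\rho_u|\leq5N^2\zeta$ and $|\hat g_u+h_u-g_u|\leq\xi/16$.
\end{lemma}
\begin{proof}
Let $R=1/(2N\zeta)\geq2$. If $\varphi$ is holomorphic and bounded by $C$ on the disc $|t|\leq R$, then Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
|\varphi(1)-\varphi(0)|\leq2C/R,\qquad|\varphi(1)-\varphi(0)-\varphi'(0)|\leq2C/R^2.
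\end{equation}
Fix $u$ and let $\mathbf{y}=(g_c)_c$. By (T2), we can apply~\eqref{eq:cauchy} with $C=N$ to $\varphi(t)=F_u(\hat{\mathbf{y}}+t(\mathbf{y}-\hat{\mathbf{y}}))$. The first bound gives $|\rho_u|\leq4N^2\zeta+\zeta\leq5N^2\zeta$. The second gives
\begin{equation}\label{eq:taylor}
g_u-\hat g_u=\rho_u+\sum_c\hat a_c(g_c-\hat g_c)+q_u,\qquad\text{where }|q_u|\leq8N^3\zeta^2.
\end{equation}

By (T2) and Cauchy's estimates, $|\partial F_u/\partial y_c|\leq2N^2$ on the polydisc of radius $1/(2N)$ about $\mathbf{y}$. Applying~\eqref{eq:cauchy} to this derivative along $\mathbf{y}+t(\hat{\mathbf{y}}-\mathbf{y})$ gives $|\hat a_c-a_c|\leq8N^3\zeta$. Let $B_0$ be defined like $B$, with $|a_c|$ in place of $b_c$. Then
\[\|B-B_0\|_\infty\leq N(8N^3\zeta+\zeta)\leq1/(2N).\]
Condition (T3) says that $\|(I-B_0)^{-1}\|_\infty\leq N$. From the identity
\[(I-B)^{-1}=(I-B_0)^{-1}+(I-B_0)^{-1}(B-B_0)(I-B)^{-1}\]
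we get $\|(I-B)^{-1}\|_\infty\leq N+\frac12\|(I-B)^{-1}\|_\infty$, which is the first claim.

Finally, let $E_u=|g_u-\hat g_u-h_u|$. Subtracting~\eqref{eq:newton} from~\eqref{eq:taylor} gives $E_u\leq8N^3\zeta^2+\sum_cb_cE_c$. Therefore
\[E_u\leq2N\cdot8N^3\zeta^2=64N^42^{-18m}\leq64\cdot2^{-2m}\xi\leq\xi/16.\qedhere\]
\end{proof}

\subsection{Estimating the correction by a branching process}

To estimate $h_u$, start with one particle of charge $1$ at $u$. A particle of charge $\omega$ at a node creates $X_c$ particles at each child $c$ of that node, and each of them has charge $\omega\hat a_c/b_c$. Here $X_c$ takes values in $\{\lfloor b_c\rfloor,\lfloor b_c\rfloor+1\}$ and has mean $b_c$, and all choices are independent. Since $b_c$ is dyadic, $X_c$ can be sampled exactly. Let $D_u$ be the total number of particles. Let $Y_u$ be the sum of $\omega\rho_{u'}$ over all particles, where $\omega$ is the charge of the particle and $u'$ is its node.

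\begin{lemma}\label{lem:branch}
Assume~\eqref{eq:good}. Then $\Ex Y_u=h_u$, $\Ex D_u\leq2N$ and $\Ex|Y_u|^2\leq1$.
\end{lemma}
\begin{proof}
Conditioning on the first generation gives
\[\Ex Y_u=\rho_u+\sum_c\hat a_c\,\Ex Y_c,\qquad\Ex D_u=1+\sum_cb_c\,\Ex D_c.\]
The first equation shows that $\Ex Y_u=h_u$. The second, with Lemma~\ref{lem:correct}, shows that $\Ex D_u\leq2N$. Since $\Var X_c\leq b_c$, the formula for the variance of a random sum gives
\[\Var D_u\leq\sum_cb_c\Var D_c+\sum_cb_c(\Ex D_c)^2\leq\sum_cb_c\Var D_c+4N^2.\]
By Lemma~\ref{lem:correct} again, $\Var D_u\leq8N^3$, so $\Ex D_u^2\leq12N^3$. Every charge has modulus at most $1$, so $|Y_u|\leq5N^2\zeta D_u$. Hence $\Ex|Y_u|^2\leq300N^7\zeta^2\leq1$.
\end{proof}

\subsection{Completing the proof of Lemma~\ref{lem:key}}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $\beta=2^{-N^2-m-7}$ and $J=6400/\xi^2$. For a node $u$ and a rational $s\geq\delta$, we define a procedure $\Est(u,s)$ such that
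\begin{equation}\label{eq:claim}
\Pr\big[\,|\Est(u,s)-g_u(s)|>\xi\,\big]\leq\beta.
\end{equation}
The algorithm outputs $\Est(r,\delta)$. Every call uses fresh randomness. To \emph{round} a number means to round its real and imaginary parts to the nearest multiples of $\xi/8$.

If $s\geq S$, the procedure uses (T4) with accuracy $\xi/2$ and rounds the result. Otherwise it performs $O(\log(1/\beta))$ independent trials, and returns the medians of the real and imaginary parts of their results. A trial works as follows.
\begin{enumerate}
\item Run $J$ independent copies of the branching process from $u$, with parameter $s$. The first time that a number $\hat g_{u'}$ is needed in this trial, set
\[\hat g_{u'}=\sum_{j=m+1}^{2m}\ell_j\,\Est(u',s_j),\]
and keep it for the rest of the trial.
\item Add $\hat g_u$ to the average of the $J$ values of $Y_u$, round, and return the result.
\end{enumerate}
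The trial instead stops and returns $0$ if it meets an undefined value, if it would create more than $200NJ$ particles in total, or if its result has modulus greater than $2N$.

\medskip\noindent\textbf{Correctness.}
The \emph{level} of $s$ is the least integer $k\geq0$ with $(1+\alpha)^ks\geq S$. We prove~\eqref{eq:claim} by induction on the level. Level $0$ is immediate. If $s$ has positive level, then every $s_j$ has smaller level.

The distribution of a trial is unchanged if we imagine that $\hat g_{u'}$ is computed in advance at every node of $T$. The tree has at most $2N^N\leq2^{N^2}$ nodes. By induction, the probability that any of these calls has error greater than $\xi$ is at most $2^{N^2}m\beta<0.01$. If none does, then~\eqref{eq:good} holds by Lemma~\ref{lem:predict}.

Fix any $\hat g$ satisfying~\eqref{eq:good}. No undefined value arises, by (T2). Consider the $J$ branching processes without the limit on their size. By Lemma~\ref{lem:branch} and Markov's inequality, they exceed the limit with probability at most $0.01$. By Chebyshev's inequality, their average differs from $h_u$ by more than $\xi/8$ with probability at most $64/(J\xi^2)=0.01$. So by Lemma~\ref{lem:correct}, with probability at least $0.97$ the trial has error at most $\xi/16+\xi/8+\xi/8<\xi/2$. By a Chernoff bound, with probability at least $1-\beta$ this happens in more than half of the trials. Both medians then have error at most $\xi/2$, which proves~\eqref{eq:claim}.

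\medskip\noindent\textbf{Running time.}
A particle needs $\hat g$ only at its own node and at the children of that node. So one call to $\Est$ directly makes at most
\[O(\log(1/\beta))\cdot200NJ\cdot(N+1)\cdot m=(N/\eps)^{O(1)}\]
further calls. The recursion has depth at most the level of $\delta$, which is $O(1+\log(S/\delta))$. Every returned value has $O(m)$ bits, and the bit length of the parameter grows by $O(\log m)$ at each level. Hence the work done in a call, apart from its recursive calls, is polynomial in $N/\eps$ and the input length. The time bound follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:ising} (the Ising model)}

We reduce to Theorem~\ref{thm:half} using Fisher's triangle construction~\cite{Fisher}. That construction gives most vertices activity $0$, whereas we need positive real parts. The following lemma will show that a small perturbation is harmless.

\subsection{Pinning spins}

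Assume that $G=(V,E)$ has no isolated vertices. A \emph{half-edge} at $v$ is a pair $(v,e)$ with $v\in e$. Let $U\subseteq V$, and let $\tau$ assign a spin $\pm1$ to each half-edge at a vertex of $U$. An assignment $\sigma$ of spins to $V\setminus U$ gives each remaining half-edge the spin of its vertex. Let $Z(U,\tau)$ be the sum, over all such $\sigma$, of $\lambda^{|\sigma^{-1}(-1)|}$ times the product of $b_e$ over the edges whose two half-edges have different spins. We write $Z(U,+)$ when $\tau$ is identically $+1$. Thus $Z(\emptyset,+)=\ZI_G(\lambda)$.

\begin{lemma}\label{lem:pin}
If $\delta'\in(0,1)$ and $|\lambda|\leq1-\delta'$, then $|Z(U,\tau)|\leq|Z(U,+)|\leq(\delta')^{-|U|}\,|\ZI_G(\lambda)|$.
\end{lemma}
\begin{proof}
Split each vertex of $U$ into vertices of degree one, one for each half-edge. Give activity $z$ to the $k$ new vertices at which $\tau=-1$, and activity $0$ to the other new vertices. The partition function is then a polynomial in $z$ of degree at most $k$. Its constant term is $Z(U,+)$ and its coefficient of $z^k$ is $Z(U,\tau)$. By Theorem~\ref{thm:LY} it has no zeros in the open unit disc, which gives the first inequality.

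For $v\notin U$, we have $Z(U,+)=Z(U\cup\{v\},+)+\lambda Z(U\cup\{v\},\tau')$, where $\tau'$ is $-1$ exactly on the half-edges at $v$. So $|Z(U,+)|\geq\delta'|Z(U\cup\{v\},+)|$ by the first inequality. The second follows by induction on $|U|$.
\end{proof}

\subsection{The reduction to matchings}

Suppose that $|\lambda|\leq1-\delta'$, and let $\eta\geq0$. Set $\nu=(1-\lambda)/(1+\lambda)$ and $t_e=(1-b_e)/(1+b_e)\in[0,1]$. Note that $\Re\nu=(1-|\lambda|^2)/|1+\lambda|^2\geq\delta'/4$ and $|\nu|\leq2/\delta'$.

We construct a weighted graph $G^*$. For a vertex $v$ of degree $d$, let $k$ be the odd member of $\{d,d+1\}$. The gadget for $v$ has triangles $p_jq_jr_j$ for $j=1,\dots,k$, one further vertex $p_{k+1}$, and edges $r_jp_{j+1}$ for $j=1,\dots,k$. All these edges have weight $1$. The triangle vertices have activity $\eta$, and $p_{k+1}$ has activity $\nu$. Assign $q_1,\dots,q_d$ to the half-edges at $v$. For each edge $e$ of $G$, join the two vertices assigned to its half-edges by an edge of weight $t_e$. The graph $G^*$ has $O(n^2)$ vertices and maximum degree $3$.

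\begin{lemma}\label{lem:fisher}
Let $C=(1+\lambda)^n\prod_e\frac{1+b_e}2$ and $\kappa=4((1+\eta)^{3n}-1)$. With the activities above,
\[\bigg|\frac{C\,P_{G^*}(\x)}{\ZI_G(\lambda)}-1\bigg|\leq\Big(1+\frac\kappa{\delta'}\Big)^n-1.\]
\end{lemma}
\begin{proof}
Fix $v$, and let $\mathbf{e}\in\{0,1\}^d$ record which edges leaving its gadget are in the matching. Let $f_v(\mathbf{e})$ be the total weight of the ways to complete the matching inside the gadget. Let $y_j$ be the indicator of the edge $r_jp_{j+1}$. Put $y_0=0$, and put $e_k=0$ if $k>d$.

Consider the contribution to $f_v$ in which a given set $W$ of triangle vertices is unmatched. The edge leaving the triangle at a vertex of $W$, if there is one, must be unused. The number of vertices of triangle $j$ left to be matched inside it must be even, that is,
\begin{equation}\label{eq:parity}
y_{j-1}+e_j+y_j+|W\cap\{p_j,q_j,r_j\}|\equiv1\pmod2.
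\end{equation}
Under these conditions there is exactly one completion. The conditions are affine over $\mathbb{F}_2$, and~\eqref{eq:parity} determines the $y_j$ as affine functions of $\mathbf{e}$. So the contribution is $\eta^{|W|}(\mathbf{1}_{A_1}+\nu\mathbf{1}_{A_0})$, where $A_1$ and $A_0$ are affine subspaces of $\mathbb{F}_2^d$, possibly empty, corresponding to $y_k=1$ and $y_k=0$. For $W=\emptyset$, since $k$ is odd, the contribution is $1$ when $\sum_je_j$ is even and $\nu$ when it is odd.

Now write $f_v(\mathbf{e})=\sum_{\tau\in\{\pm1\}^d}\hat f_v(\tau)\prod_j\tau_j^{e_j}$. The term $W=\emptyset$ contributes $(1+\nu)/2=1/(1+\lambda)$ at the all-plus vector and $(1-\nu)/2=\lambda/(1+\lambda)$ at the all-minus vector. The Fourier coefficients of the indicator of an affine subspace have absolute sum at most $1$. Also $|1+\lambda|(1+|\nu|)\leq4$ and $k\leq n$. Therefore
\[(1+\lambda)\hat f_v=\mathbf{1}_{\text{all plus}}+\lambda\mathbf{1}_{\text{all minus}}+\psi_v,\qquad\text{where }\sum_\tau|\psi_v(\tau)|\leq\kappa.\]
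Summing over the edges between gadgets gives
\[P_{G^*}(\x)=\sum_\tau\ \prod_{v\in V}\hat f_v(\tau_v)\prod_{e=uv\in E}\big(1+t_e\tau_{(u,e)}\tau_{(v,e)}\big),\]
where $\tau$ assigns spins to all half-edges and $\tau_v$ is its restriction to those at $v$. The factor for $e$ is $2/(1+b_e)$ if the two spins agree and $2b_e/(1+b_e)$ otherwise. Expanding according to the set $U$ of vertices at which $\psi_v$ is chosen, we obtain
\[C\,P_{G^*}(\x)=\sum_{U\subseteq V}\ \sum_{(\tau_v)_{v\in U}}Z(U,\tau)\prod_{v\in U}\psi_v(\tau_v).\]
The term $U=\emptyset$ is $\ZI_G(\lambda)$. By Lemma~\ref{lem:pin}, the term for $U$ has modulus at most $(\kappa/\delta')^{|U|}|\ZI_G(\lambda)|$. Summing over $U\neq\emptyset$ proves the lemma.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:ising}}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
We have $\ZI_G(\lambda)=\lambda^n\ZI_G(1/\lambda)$. If $|\lambda|>1$, then $1/\lambda$ is at distance at least $\delta/2$ from the zeros, since these lie on the unit circle. So we may assume that $|\lambda|\leq1$ and that $\lambda$ is at distance at least $\delta/2$ from the zeros. Let $\delta'=\eps\delta/(16n)$, and replace $\lambda$ by $(1-\delta')\lambda$. By Lemma~\ref{lem:move}, this changes $\ZI_G(\lambda)$ by a factor $\e^z$ with $|z|\leq\eps/4$. Remove any isolated vertices, each of which contributes a factor $1+\lambda$.

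Take $\eta=\eps\delta'/(200n^2)$. Then $\kappa\leq24n\eta$, so $n\kappa/\delta'\leq0.12\eps$. By Lemma~\ref{lem:fisher}, $C\,P_{G^*}(\x)=\ZI_G(\lambda)\e^z$ with $|z|\leq\eps/4$. The activities in $G^*$ have real part at least $\eta$ and modulus at most $2/\delta'$. Applying Theorem~\ref{thm:half} to $G^*$ with accuracy $\eps/4$ proves the first part.

To locate the zeros, let $h=\eps/2$ and $\varrho=1-h^2/(50n)$. Take the branch of $\log\ZI_G$ on the open unit disc that vanishes at $0$. For $t\in[0,\pi]$, let
\[\Phi(t)=\frac{nt}{\pi}-\frac2\pi\Im\log\ZI_G(\varrho\e^{\im t})=\sum_{j=1}^n\frac1{2\pi}\int_{-t}^t\frac{1-\varrho^2}{|\e^{\im(t'-\phi_j)}-\varrho|^2}\,dt'.\]
The second equality follows by differentiating in $t$, using $\ZI_G(\lambda)=\prod_j(1-\lambda\e^{-\im\phi_j})$ and the symmetry of the zeros under conjugation. The integrand is the Poisson kernel. It has mean $1$ over the circle, and it is at most $\pi^2(1-\varrho)/h^2<1/(5n)$ at angular distance at least $h$ from $\phi_j$. So the $j$th summand lies in $[0,1]$, is at least $1-1/(5n)$ if $|\phi_j|\leq t-h$, and is at most $1/(5n)$ if $|\phi_j|\geq t+h$.

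On the disc $|\lambda|\leq(1+\varrho)/2$, the distance to the zeros is at least $(1-\varrho)/2$, and the derivative of $\log\ZI_G$ has modulus at most $2n/(1-\varrho)$. Take an evenly spaced grid in $[0,\pi]$ of polynomial size, including both ends, with spacing at most $(1-\varrho)/(100n)$. For each grid point $t$, apply the first part with accuracy $1/100$ at a point of $\mathbb{Q}[\im]$ within $(1-\varrho)/(100n)$ of $\varrho\e^{\im t}$. The logarithm changes by at most $1/50$ between consecutive grid points, so we can follow its imaginary part from the value $0$ at $t=0$. This gives $\Phi$ within $1/10$ on the grid. The estimates satisfy~\eqref{eq:count} with $|\phi_j|$ in place of $\theta_j$. Since also $\Phi(\pi)=n$, the rule following~\eqref{eq:count} finds each $|\phi_j|$ within $2h=\eps$.
\end{proof}

\section{Proof of Theorem~\ref{thm:shearer} (the independence polynomial)}

We use the standard deletion recurrence and its comparison with negative activities; see~\cite{SS,Weitz,HSV}.

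\begin{proof}[Proof of Theorem~\ref{thm:shearer}]
Let $q_v=(1+\delta)|z_v|$. Setting variables to zero shows that $I_{G'}$ has no zeros on the polydisc $|y_v|\leq q_v$, for every induced subgraph $G'$. By continuity, $I_{G'}(-\mathbf{q})>0$, and in particular $q_v<1$. For a vertex $v$ of $G'$, let $R(G',v)=I_{G'}/I_{G'-v}-1$. If $v$ has neighbours $v_1,\dots,v_d$ in $G'$, then at activities $\mathbf{y}$,
\begin{equation}\label{eq:indrec}
R(G',v)=y_v\prod_{j=1}^d\frac1{1+R(G'-\{v,v_1,\dots,v_{j-1}\},v_j)}.
\end{equation}
Unfolding~\eqref{eq:indrec} gives a tree whose depth and numbers of children are at most $n$. Write $R_u(\mathbf{y})$ for the value at a node $u$, and $q_u$ for the radius at its vertex.

Let $r_u(t)=-R_u(-t\mathbf{q})$, so that $r_u(t)=tq_u/\prod_c(1-r_c(t))$. Positivity at $-\mathbf{q}$ gives $0\leq r_u(1)<1$. By induction from the leaves,
\begin{equation}\label{eq:compare}
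|R_u(\mathbf{y})|\leq r_u(t)\leq t\,r_u(1)\leq t\qquad\text{whenever $t\in[0,1]$ and $|y_v|\leq tq_v$ for all $v$.}
\end{equation}

Consider the recurrence~\eqref{eq:indrec} with activities $\mathbf{y}(s)=\frac{1+\delta}{1+s}\,\mathbf{z}$, so that $\mathbf{y}(\delta)=\mathbf{z}$. We claim that it is $(N,\delta,S)$-tame for $N=\lceil32n^2/\delta^2\rceil$ and $S=8n^2$. For $\Re s>0$, we can use~\eqref{eq:compare} with $t=1/|1+s|$, and this gives (T1).

Let $s\in[\delta,S]$ and $t=1/(1+s)$, so that $1-t\geq\delta/3$. If the value at a child $c$ is changed by at most $1/N$, its factor in the denominator of~\eqref{eq:indrec} still has modulus at least $(1-r_c(t))(1-3/(\delta N))$. The result therefore has modulus at most $r_u(t)(1-3/(\delta N))^{-n}\leq2$. This gives (T2).

For (T3), we have $|a_c|=|R_u|/|1+R_c|\leq r_u(t)/(1-r_c(t))$. Let $\bar A(u,u')$ be the influence defined with these upper bounds in place of $|a_c|$. Differentiating the recurrence for $r_u$ gives
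\[t\,r_u'(t)=r_u(t)+\sum_c\frac{r_u(t)}{1-r_c(t)}\,t\,r_c'(t),\qquad\text{and so}\qquad t\,r_u'(t)=\sum_{u'\in T_u}\bar A(u,u')\,r_{u'}(t).\]
By~\eqref{eq:compare}, $r_u$ is bounded by $1$ on the complex unit disc, so $|r_u'(t)|\leq1/(1-t)\leq3/\delta$. For a child $c$ of $u'$, we have $\bar A(u,c)\leq(3/\delta)\bar A(u,u')r_{u'}(t)$. Hence the total influence is at most $1+9n/\delta^2\leq N$.

For (T4), let $s\geq S$ and assign the value $0$ to the nodes $k$ levels below $u$. The activities have modulus at most $1/S$. So do the true and the truncated values, by the induction that proves~\eqref{eq:compare}. On the polydisc of radius $1/S$ about $0$, each partial derivative of~\eqref{eq:indrec} with respect to a child has modulus at most $S^{-1}(1-1/S)^{-n-1}\leq2/S$. So the error at $u$ is at most $(2n/S)^k=(4n)^{-k}$, and at most $2n^k$ nodes are visited. This proves the claim.

Finally, $I_G(\mathbf{z})=\prod_j(1+R(G_j,v_j))$, with $G_j$ and $v_j$ as in~\eqref{eq:telescope}. Each factor has modulus at least $\delta/3$. It therefore suffices to compute each ratio within $\eps\delta/(6n)$, which Lemma~\ref{lem:key} does in the stated time.
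\end{proof}

\section{Hardness at exponentially small distance}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By~\cite[Theorem 1]{BGGS}, approximating $|Z_{G_0}(\gamma)|$ within a factor $1.01$ is $\numP$-hard for graphs $G_0$ of maximum degree $\Delta$ with $Z_{G_0}(\gamma)\neq0$. Let $G_0$ be such a graph with $n_0$ vertices, and let $q$ be the denominator of $\gamma$. Then $q^{n_0}Z_{G_0}(\gamma)$ is a non-zero integer, so $|Z_{G_0}(\gamma)|\geq q^{-n_0}$. The graph has at most $2^{\Delta n_0}$ matchings. Hence, for some integer $C$ depending only on $\Delta$ and $\gamma$, we have $|Z_{G_0}'|\leq C^{n_0}$ within distance $1$ of $\gamma$.

Add isolated vertices to $G_0$ to obtain a graph $G$ with $n=\poly(n_0)$ vertices, where $2^{\lceil n^c\rceil}\geq2^{10}(Cq)^{n_0}$. Then $Z_G=Z_{G_0}$ and
\[\big|Z_G(\gamma+2^{-\lceil n^c\rceil}\im)-Z_{G_0}(\gamma)\big|\leq2^{-10}\,|Z_{G_0}(\gamma)|.\]
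So an approximation of $|Z_G(\gamma+2^{-\lceil n^c\rceil}\im)|$ within a factor $1.001$ is an approximation of $|Z_{G_0}(\gamma)|$ within a factor $1.01$.
\end{proof}

\end{document}
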